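\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=.9in]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\dxi}{\partial_{\bar\xi}}
\newcommand{\Ghat}{\widehat{G}}
\newcommand{\ahat}{\widehat{\alpha}}
\newcommand{\nab}{\nabla^{\mathrm{ab}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\rule{1.2mm}{3mm}\par\medskip}

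\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{condition}[thm]{Condition}

\begin{document}

\title{The exponent of convergence of large-scale solutions\\ of Hitchin's equations in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(E,\theta)$ be a stable Higgs bundle of degree $0$ on a compact Riemann surface, given by a line bundle on the normalization of its spectral curve. Mochizuki and Szab\'o showed that the harmonic metrics of $(E,t\theta)$ tend to a decoupled metric like $e^{-\epsilon t}$ for some $\epsilon>0$. We prove that $\epsilon$ can be any number less than twice the mass of the lightest BPS web, in every rank and whatever the singularities of the spectral curve. For every smooth spectral curve we also find the leading term of the error at almost every point. This determines the optimal exponent.
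\end{abstract}

\section{Introduction}

\subsection{Background}

Throughout, $(E,\theta)$ is a Higgs bundle of rank $r\geq2$ on a compact connected Riemann surface $X$. We write $\Sigma\subset T^*X$ for its spectral curve, $\pi:\Sigma\to X$ for the projection, and $\lambda$ for the tautological $1$-form. We suppose that the set $D$ of points $x$ at which $\Sigma_x=\pi^{-1}(x)$ has fewer than $r$ elements is finite, and we put $\Sigma^\circ=\pi^{-1}(X\setminus D)$. For $t\geq1$, $h_t$ denotes a harmonic metric of $(E,t\theta)$, that is, a solution of
\[
R(h_t)+t^2[\theta,\theta^\dagger_{h_t}]=0 .
\]

\begin{condition}\label{cond}
$(E,\theta)$ is stable of degree $0$, and it is the direct image of a line bundle $L$ on the normalization $\widetilde\Sigma$ of $\Sigma$.
\end{condition}

This holds, for instance, if $\deg E=0$ and $\Sigma$ is smooth and connected. It forces $\widetilde\Sigma$ to be connected. Under this condition we take $\det h_t$ independent of $t$. The bundle $L_{|\Sigma^\circ}$ has a flat metric, unique up to a constant, such that $\log(|e|^2|y|^{n-1})$ is bounded whenever $e$ is a local frame of $L$ and the map $\widetilde\Sigma\to X$ is written as $z=y^n$. Its direct image, normalized to have determinant $\det h_t$, is the decoupled metric $h_\infty$. Let $\nabla_\infty$ be its Chern connection, and define $s_t$ by $h_t(\cdot,\cdot)=h_\infty(s_t\,\cdot,\cdot)$.

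The main theorem of Mochizuki and Szab\'o \cite[Theorem 1.7]{MS} says that, under Condition \ref{cond}, each Sobolev norm of $s_t-\id$ on a relatively compact open subset of $X\setminus D$ is $O(e^{-\epsilon t})$ for some $\epsilon>0$. It extends results of Mazzeo--Swoboda--Weiss--Witt \cite{MSWW} in rank two, of Collier--Li \cite{CL} for cyclic Higgs bundles, and of Fredrickson \cite{Fr}. It rests on Mochizuki's theorem \cite{Mo1} that the eigenlines of $\theta$ become orthogonal exponentially fast; see also \cite{SS}. No value of $\epsilon$ is given in \cite{MS}, and so we ask:
\begin{description}
\item[Q] What is the best exponent $\epsilon$, and what is the leading term of $s_t-\id$?
\end{description}
Explicit exponents have been obtained in rank two \cite{DN,Mo2} and in the cyclic case \cite{CL}. Gaiotto, Moore and Neitzke \cite{GMN1,GMN2,GMN3} predicted that in every rank the corrections to $h_\infty$ are Bessel functions indexed by BPS states; see also \cite{CV,Ne}. We know of no earlier proof of this for general Higgs bundles of higher rank.

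\subsection{Main results}

\subsubsection{Webs}

The exponents are masses of the webs of \cite{GMN3}. A \emph{label} over $x\in X$ is a pair $p=(a,b)$ of distinct points of $\Sigma_x$, and we put $\lambda_p=a-b\in T_x^*X$. The labels form the complement $\cR$ of the diagonal $\Delta$ in $\Sigma\times_X\Sigma$. A \emph{trajectory} of phase $\vartheta$ and mass $\ell\geq0$ is a continuous path $p:[0,\ell]\to\Sigma\times_X\Sigma$ such that, for $u>0$, $p(u)$ is a label and its projection $x(u)$ satisfies
\[
\lambda_{p(u)}(x'(u))=e^{i\vartheta}.
\]
\emph{Open webs} of phase $\vartheta$ are the finite trees obtained by the following two rules.
\begin{itemize}
\item A trajectory from a point of $\Delta$ to a label $p$ is an open web with root $p$. It is called a leaf.
\item Two open webs with roots $(a,c)$ and $(c,b)$, where $a\neq b$, together with a trajectory from $(a,b)$ to a label $p$, form an open web with root $p$.
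\end{itemize}
A \emph{closed web} is a pair of open webs of the same phase with roots $(a,b)$ and $(b,a)$. The mass of a web is the sum of the masses of its trajectories. Allowing all phases, we set
\[
m(x)=\inf\{\text{masses of open webs with root over }x\},\qquad
M=\inf\{\text{masses of closed webs}\}.
\]
They depend only on $\Sigma$. We have $M>0$, and $m$ has a positive lower bound on each compact subset of $X\setminus D$ (\S\ref{ss:bdry}). In rank two, $m(x)$ is the distance from $x$ to $D$ in the flat metric $|\lambda_p|$, and $M$ is the length of the shortest saddle connection.

\subsubsection{The general case}

The first result does not need Condition \ref{cond}.

\begin{thm}\label{thm:A}
Let $K\subset X\setminus D$ be compact, and let $\tau<\inf_Km$. There is $C>0$ such that, for large $t$,
\[
|h_t(v,v')|\leq Ce^{-2\tau t}|v|_{h_t}|v'|_{h_t}
\]
whenever $v$ and $v'$ lie in distinct eigenlines of $\theta$ over a point of $K$.
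\end{thm}

The second has exactly the hypothesis of \cite[Theorem 1.7]{MS}. Its proof does not use that theorem.

\begin{thm}\label{thm:B}
Assume Condition {\rm\ref{cond}}. Let $K\subset X\setminus D$ be compact, and let $\tau<\min\{\inf_Km,\,M\}$. Then, for every $\ell\geq0$,
\[
\|s_t-\id\|_{C^\ell(K)}=O(e^{-2\tau t})\qquad(t\to\infty).
\]
\end{thm}

\subsubsection{The smooth case}

Different webs may cancel, so the exact exponent is the least mass that survives a weighted count. Let $\Sigma$ be smooth and connected, with arbitrary ramification. A \emph{charge} $\gamma$ at $x$ is a homology class of paths in $\Sigma$ which either are closed or join two points of $\Sigma_x$. Put $Z_\gamma=\int_\gamma\lambda$, and let $\Hol_\gamma$ be the parallel transport of $\nabla_\infty$ along a path representing $\gamma$. In \S\ref{s:smooth} we attach to $\gamma$ an endomorphism $A_\gamma(x)$ of $E_x$. It is the product of $\Hol_\gamma$ and a coefficient which is computed from the spectral networks of $\Sigma$ and does not depend on $L$. We set
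\[
m_*(x)=\min\{|Z_\gamma| : A_\gamma(x)\neq0\},\qquad
A(x)=\sum_{|Z_\gamma|=m_*(x)}A_\gamma(x).
\]
The sum is finite. Let $K_0(y)\sim\sqrt{\pi/2y}\,e^{-y}$ be the modified Bessel function.

\begin{thm}\label{thm:C}
Suppose that $\Sigma$ is smooth and connected and that $\deg E=0$. The following holds for all $x$ outside a countable union of real analytic arcs depending only on $\Sigma$. If $m_*(x)<\infty$, there is $\delta>0$ such that
\[
s_t(x)=\id+\frac1{\pi i}K_0\bigl(2t\,m_*(x)\bigr)A(x)+O\bigl(e^{-2(m_*(x)+\delta)t}\bigr).
\]
Moreover, $A(x)\neq0$ for all $L$ outside a proper real analytic subset of the Picard torus. For such $L$,
\[
|s_t(x)-\id|\asymp t^{-1/2}e^{-2m_*(x)t}.
\]
If $m_*(x)=\infty$, then $s_t(x)-\id$ decays faster than any exponential.
\end{thm}

Thus $2m_*(x)$ is the optimal exponent at $x$ over the fibre of the Hitchin map. We have $m_*\geq\min\{m,M\}$. In \S\ref{ss:ex} we show that equality holds at almost all points near a simple branch point, and that the term $M$ does occur. So Theorem \ref{thm:B} cannot be improved in general. For singular $\Sigma$ we prove only the upper bound, and for special $L$ the coefficient $A(x)$ may vanish.

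An outline of the proofs is as follows. We regard the flat connections $\nabla_{h_t}+t\zeta^{-1}\theta+t\zeta\theta^\dagger$ as a single flat operator on $X\times\CC^*$. In \S\ref{s:gauge} we choose a gauge in which the $(a,b)$-entry of its connection form almost vanishes along trajectories of phase $\arg\zeta$. Flatness then becomes an ordinary differential equation along these trajectories, and it bounds each entry by the masses of approximate webs. These converge to true webs by \S\ref{s:webs}. In \S\ref{s:rate} we recover $h_t$ by Cauchy's formula in $\zeta$. Its diagonal part is governed by a holomorphic $1$-form on $\widetilde\Sigma$, so no model solutions near $D$ are needed. In \S\ref{s:smooth} we compute the Stokes factors.

\begin{rem}\rm
Several ideas come from elsewhere. The Riemann--Hilbert picture, and the rules in \S\ref{s:smooth} which produce $A_\gamma$, are those of \cite{GMN1,GMN2,GMN3}. Spectral networks filtered by mass are studied in \cite{CN,Ku}. Integration of a Maurer--Cartan equation along flow trees appears in \cite{Fu,CLM}. In rank two, the holomorphic form of Lemma \ref{lem:eta} was introduced by Mochizuki \cite{Mo2}. Lemma \ref{lem:airy} is the known rigidity of the Airy equation, proved by an index argument in the manner of \cite{Ka}; compare \cite{HJ}.
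\end{rem}

\section{Preliminaries on webs}\label{s:webs}

\subsection{Boundary paths}\label{ss:bdry}

For $P\in D$ we fix a small coordinate disc $U_P=\{|z|<1\}$, and we put $B(\varrho)=\bigcup_P\{|z|<\varrho\}$. Each component of $\pi^{-1}(U_P)$ is a union of discs meeting at one point $Q\in\Sigma_P$. We call it the \emph{block} $Q$. On it $\lambda$ has a primitive $W$ with $W(Q)=0$.

A label $p=(a,b)$ over $U_P$ is \emph{inner} if $a$ and $b$ are in the same block, and \emph{outer} otherwise. For an inner label put $W_p=W(a)-W(b)$. This is a non-zero Puiseux series in $z$. After shrinking $U_P$ we therefore have
\begin{equation}\label{eq:W}
0<|W_p|\leq C|z|\,|\lambda_p/dz|,
\end{equation}
and every inner label with $e^{-i\vartheta}W_p>0$ is the root of a leaf of mass $|W_p|$. Such labels and leaves are called \emph{primary}.

Going around an open web with root $(a,b)$ gives a path $\gamma$ in $\Sigma$ from $b$ to $a$. Likewise a closed web gives a loop. In both cases
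\begin{equation}\label{eq:Z}
\int_\gamma\lambda=e^{i\vartheta}\cdot\text{mass}.
\end{equation}

\begin{lem}\label{lem:finite}
The boundary paths of the webs of mass at most $N$ are homotopic, with fixed end points, to paths of bounded length.
\end{lem}
\pf Outside $B(1/2)$, $|\lambda_p|$ is bounded below. Hence the part of the path lying there has bounded length, and the path crosses $B(1)\setminus B(1/2)$ a bounded number of times. The blocks are contractible, so each visit to a block can be shortened.\qed

In particular, closed webs of bounded mass have finitely many masses and phases, and $M>0$. Every leaf starts over $D$, so $m$ is locally bounded below by a positive number on $X\setminus D$.

\subsection{Approximate webs}

Let $V_p$ be the tangent vector with $\lambda_p(V_p)=e^{i\vartheta}$. For small $\epsilon>0$ we modify it at outer labels. If $p$ has blocks $(Q,Q')$, we put
\[
V^\epsilon_p=\chi V_{(Q,Q')}+(1-\chi)V_p .
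\]
Here $V_{(Q,Q')}$ is constant in the coordinate $z$, and $\chi$ is a cut-off equal to $1$ on $B(3\epsilon)$ and supported in $B(4\epsilon)$. For all other labels put $V_p^\epsilon=V_p$. Let $\cR_\epsilon$ be $\cR$ with the inner labels over $B(2\epsilon)$ removed.

An \emph{$\epsilon$-web} is defined like an open web, with three changes.
\begin{itemize}
\item All labels lie in $\cR_\epsilon$, and the edges satisfy $x'=V^\epsilon_p$. Mass is still the total time.
\item Over $\overline{B(2\epsilon)}$, an outer label may jump to another label with the same blocks.
\item Leaves start at inner labels over $\del B(2\epsilon)$.
\end{itemize}
Let $\phi_\epsilon(p,\vartheta)$ be the infimum of the masses of $\epsilon$-webs with root $p$ and phase $\vartheta$. We set
\[
\phi(p,\vartheta)=\liminf_{(\epsilon,p',\vartheta')\to(0,p,\vartheta)}\phi_\epsilon(p',\vartheta').
\]
This function is lower semicontinuous on $\cR\times S^1$.

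\begin{prop}\label{prop:cpt}
If $\phi(p,\vartheta)<\infty$, there is an open web with root $p$, phase $\vartheta$, and mass at most $\phi(p,\vartheta)$.
\end{prop}

The difficulty is that an $\epsilon$-web may have very many leaves. We fix $\vartheta$ and omit it from the notation.

\begin{lem}\label{lem:light}
There is $\delta_0>0$ such that, if $\phi(p)<\delta_0$, then $p$ is primary and $|W_p|\leq\phi(p)$.
\end{lem}
\pf Take $\delta_0$ less than the mass needed to cross $B(1/2)\setminus B(1/4)$. An $\epsilon$-web of mass less than $\delta_0$ lies over one disc $U_P$. All its labels are inner, because joining two inner labels gives an inner label. In particular $p$ is inner.

Let $\Lambda(\varrho)$ be the sum of $|\lambda_q/dz|$ over the points $q$ of the web above $|z|=\varrho$. The coarea formula gives $\int\Lambda\,d\varrho\leq\delta_0$. So there is $\varrho\in(2\epsilon,\sqrt\epsilon)$ with $\varrho\Lambda(\varrho)=O(1/|\log\epsilon|)$. Starting from the root $p'$, cut each branch where it first meets this circle. Let $\ell$ be the mass of the part containing the root, and let $\vartheta'$ be the phase. Since $W$ is additive at junctions, (\ref{eq:W}) gives
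\[
|W_{p'}-e^{i\vartheta'}\ell|\leq C\varrho\Lambda(\varrho).
\]
In the limit, $e^{-i\vartheta}W_p\in[0,\phi(p)]$. Finally $W_p\neq0$.\qed

\begin{lem}\label{lem:step}
Let $p$ lie over $X\setminus D$, with $\phi(p)<\infty$. There is a trajectory $q(u)$ followed backwards from $q(0)=p$, for $0\leq u\leq\ell\leq\phi(p)$, with the following properties. For $u<\ell$ it stays over $X\setminus D$ and $\phi(q(u))\leq\phi(p)-u$. Moreover one of the following holds:
\begin{itemize}
\item[\rm(a)] $q(\ell)\in\Delta$;
\item[\rm(b)] $q(\ell)$ is a label over $D$, and $\ell+\phi(q(\ell))\leq\phi(p)$;
\item[\rm(c)] $q(\ell)=(a,b)$ lies over $X\setminus D$, and $\ell+\phi(a,c)+\phi(c,b)\leq\phi(p)$ for some $c\neq a,b$.
\end{itemize}
\end{lem}
\pf Take a sequence of $\epsilon$-webs realizing $\phi(p)$ such that the masses of their root edges converge, say to $\ell'$. These edges converge to the backward trajectory from $p$ as long as it avoids $D$. If it avoids $D$ on $[0,\ell']$, the root edges end at junctions, and we get (c). Otherwise it tends to a point over $D$ at a time $\ell\leq\ell'$. We then get (a), or (b) by semicontinuity.\qed

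A \emph{chain} is a sequence of backward trajectories separated by splittings of $(a,b)$ into $(a,c)$ and $(c,b)$. At each splitting one of the two new labels is primary, and the chain continues with the other.

\begin{lem}\label{lem:cone}
Every direction at $P$ is the axis of a small convex open sector $\cC$ over which a chain has at most $2r$ splittings.
\end{lem}
\pf Choose $\cC$ so that each $\arg W_{(a,c)}$ varies by less than $\pi/2$ on it. Write $a\to c$ if $(a,c)$ is primary at some point of $\cC$. Then $\mathrm{Re}(e^{-i\vartheta}W_{(a,c)})>0$ on all of $\cC$, so this relation has no cycles. A splitting either replaces $a$ by some $c$ with $a\to c$, or replaces $b$ by some $c$ with $c\to b$.\qed

\subsection{Proof of Proposition \ref{prop:cpt}}

Call $p$ \emph{good} if it satisfies the conclusion, and \emph{heavy} if $\phi(p)\geq\delta_0$. To \emph{unfold} a label over $X\setminus D$ means to apply Lemma \ref{lem:step} repeatedly. In case (c), if one of the two labels is not heavy, it is primary, and we continue with the other. If both are heavy, we stop.

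For each label $p=(Q,Q')$ over a point $P\in D$, choose a sector $\cC$ as in Lemma \ref{lem:cone} with axis $-V_p$. Choose $\delta_1\in(0,\delta_0)$, the same for all these labels, so small that the following holds. During a time $2\delta_1$, a backward path starting near $P$ with blocks $(Q,Q')$ stays within the radius of $\cC$, and its velocity lies within half the opening of $\cC$. We require this for true trajectories, and for edges of $\epsilon$-webs with small $\epsilon$ and phase near $\vartheta$.

By induction, we may assume that every label $q$ with $\phi(q)<j\delta_1$ is good, and that $\phi(p)<(j+1)\delta_1$.

\emph{Case 1: $p=(Q,Q')$ lies over $P\in D$.} Take $\epsilon$-webs realizing $\phi(p)$. From the root, follow the edges with blocks $(Q,Q')$. Stop at time $\delta_1$, or earlier at a junction involving a third block $Q''$. If the stopping times tend to $0$ along a subsequence, then
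\[
\phi(Q,Q'')+\phi(Q'',Q')\leq\phi(p).
\]
Both labels are heavy, hence good by induction, and so $p$ is good.

Otherwise, limits of the labels reached at small fixed times give labels $p_n\to p$ over $\cC$ with $\phi(p_n)\leq\phi(p)$. Unfold $p_n$ until the chain has run for time $\delta_1$ or splits into two heavy labels. The chain stays over $\cC$, so it has at most $2r$ splittings. It has one or two free ends $q$, and each satisfies $\phi(q)\leq\phi(p)-\delta_1$. Its mass, including the primary leaves, is at most $\phi(p)-\sum\phi(q)$.

Pass to a convergent subsequence of these chains, discarding primary leaves which shrink to a point. No free end tends to $\Delta$. Indeed, the other end would then tend to $p$, and we would have $\phi(p)\leq\phi(p)-\delta_1$. By semicontinuity both inequalities survive in the limit. The limiting ends are good by induction, so $p$ is good.

\emph{Case 2: $p$ lies over $X\setminus D$.} Unfold $p$. If the process stops, it does so in case (a), in case (b), or at two heavy labels. Then $p$ is good, by Case 1 and the induction hypothesis.

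Otherwise we get an infinite chain of total mass at most $\phi(p)$. The masses of its primary leaves tend to $0$, so the splitting points approach $D$. Crossing a fixed annulus costs a definite mass. Hence the chain converges to a point $P\in D$, and its blocks $(Q,Q')$ are eventually constant. If $Q\neq Q'$, its velocity converges, so it eventually lies in a sector of Lemma \ref{lem:cone}. This is impossible. If $Q=Q'$, let $q$ be a label far along the chain. By additivity, $e^{-i\vartheta}W_q$ is the total mass beyond $q$. So $q$ is primary, and we can replace everything beyond $q$ by one leaf of the same mass.\qed

\section{A gauge adapted to the trajectories}\label{s:gauge}

\subsection{Local estimates}

From now on $t$ is large and $h=h_t$. A family of tensors is \emph{tempered} if it and each of its covariant derivatives are bounded by powers of $t$. We use $h$, $\nabla_h$ and a fixed K\"ahler metric here. We write $A\in\cO(\tau)$ if $e^{2\tau t}A$ is tempered. By the interpolation inequalities, a tempered family which is $O(e^{-2\tau t})$ belongs to $\cO(\tau')$ on smaller sets, for every $\tau'<\tau$.

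We use two known facts about a harmonic bundle with Higgs field $f\,dz$ on a disc. The conclusions hold on any smaller disc, with constants independent of the harmonic bundle.
\begin{description}
\item[(F1)] \cite{Si}, \cite[Proposition 4.1]{MS}. A bound on the eigenvalues of $f$ gives bounds on $f$ and on all its covariant derivatives.
\item[(F2)] \cite[Proposition 2.3]{Mo1}. Suppose that $f=\bigoplus f_j$, and that the eigenvalues of $f_j$ are within $d/100$ of a number $c_j$. Here $d=\min_{j\neq j'}|c_j-c_{j'}|\geq1$ and $|c_j|\leq C_0d$. Then the projections $\Pi_j$ satisfy $|\Pi_j-\Pi_j^\dagger|\leq Ce^{-\delta d}$, where $C$ and $\delta>0$ depend on $C_0$, the rank and the radii.
\end{description}

Near $x_0\in X$ we have a decomposition $E=\bigoplus_{Q\in\Sigma_{x_0}}E_Q$, with projections $\Pi_Q$. If $x_0\notin D$, the summands are the eigenlines $E_a$. We write $A_{ab}=\Pi_aA\Pi_b$ and $A_{QQ'}=\Pi_QA\Pi_{Q'}$.

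\begin{lem}\label{lem:apriori}
The Higgs field is bounded and tempered. Near $x_0$, $\Pi_Q$ is tempered and $\Pi_Q-\Pi_Q^\dagger\in\cO(\delta)$ for some $\delta>0$. Moreover, if $z$ is a coordinate centred at $x_0$,
\[
\lim_{\varrho\to0}\ \limsup_{t\to\infty}\ \sup_{|z|\leq\varrho}\bigl|(\theta-Q)\Pi_Q\bigr|_h=0 .
\]
\end{lem}
\pf Write $\theta=f\,dz$. Applying (F1) on discs of radius $1/t$ gives $|\nabla_h^jf|\leq C_jt^j$. The projection $\Pi_Q$ is a contour integral of the resolvent of $f$, so it is tempered. The second claim now follows from (F2) and interpolation.

Hitchin's equation gives $\del_z\del_{\bar z}|f|^2\geq t^2|[f,f^\dagger]|^2$. By Jensen's formula, the Laplacian of a bounded subharmonic function has mass $O(1/\log t)$ on a disc of radius $1/t$. As $|\nabla_hf|\leq Ct$, it follows that $[f,f^\dagger]\to0$ uniformly. So every limit of $f$ in orthonormal frames is normal. For a normal operator, the norm on an invariant subspace is the spectral radius there. This proves the last claim.\qed

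Fix a small $\epsilon$. Let $\chi$ be a cut-off supported in $B(\epsilon)$ and equal to $1$ near $D$. Define a metric
\[
k=\chi\bigoplus_Qh_{|E_Q}+(1-\chi)\bigoplus_ah_{|E_a},
\]
and write $h=k\sigma$. Then $\sigma-\id\in\cO(\delta)$ on $X$. The number $\delta>0$ now depends on $\epsilon$, and we decrease it when necessary. We may therefore use $k$ and $\nabla_k$ in the definition of $\cO(\tau)$. The blocks are $k$-orthogonal, and outside $B(\epsilon)$ so are the eigenlines.

\subsection{The family of flat connections}

On $\CC^*$ we write $\zeta=e^\xi$ and $\xi=\rho+i\vartheta$, and we put $w=1/\cosh\rho$. Differential forms on $X\times\CC^*$ are taken modulo $d\zeta$. Set
\[
\DD_k=\nabla_k+t\zeta^{-1}\theta+t\zeta\theta_k^\dagger+d\bar\xi\,\dxi ,
\]
and define $\DD_h$ in the same way. Then $\DD_h^2=0$. The operator $\DD_k$ preserves the blocks, and outside $B(\epsilon)$ it preserves the eigenlines.

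The \emph{components} of a $1$-form $\alpha=\alpha_X+\alpha_\xi\,d\bar\xi$ are $\alpha_X$ and $\alpha_\xi/w$. We let $|\alpha|$ be the norm of this pair. The class $\cO(\tau)$ is defined through the components. We include $\del_\rho$ and $\del_\vartheta$ among the derivatives, and the bounds must be uniform on $\CC^*$. If $g\in\cO(\tau)$, then $\DD_k(wg)$ and $w\DD_kg$ belong to $\cO(\tau)$.

Let $G_0=\id+\chi(\rho)(\sigma^{-1}-\id)$, where now $\chi=0$ for $\rho\leq-1$ and $\chi=1$ for $\rho\geq1$. A \emph{gauge} is an automorphism $G=G_0(\id+wg)$ with $g\in\cO(\delta)$. It satisfies $G(0)=\id$ and $G(\infty)=\sigma^{-1}$. Define $\alpha$ by
\[
G^{-1}\DD_hG=\DD_k+\alpha .
\]
For $G=G_0$ we find
\begin{align*}
\alpha&=\sigma^{-1}\del_k\sigma+t\zeta(\sigma^{-1}\theta_k^\dagger\sigma-\theta_k^\dagger)&&(\rho\leq-1),\\
\alpha&=-(\delbar\sigma)\sigma^{-1}+t\zeta^{-1}(\sigma\theta\sigma^{-1}-\theta)&&(\rho\geq1).
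\end{align*}
Hence $\alpha\in\cO(\delta)$ for every gauge. Outside $B(\epsilon)$, the factor $\id+wg$ changes the diagonal of $\alpha_X$ by $O(w)$. So there
\begin{equation}\label{eq:ends}
(\alpha_X)_{aa}(0)=(\sigma^{-1}\del_k\sigma)_{aa},\qquad
(\alpha_X)_{aa}(\infty)=-\overline{(\sigma^{-1}\del_k\sigma)_{aa}}.
\end{equation}

A \emph{chart} $(O,H,V)$ consists of a disc, a summand of $\End(E)_{|O}$ and a vector field, of one of two kinds.
\begin{itemize}
\item $O$ is disjoint from $\overline{B(\epsilon)}$, $H=\Hom(E_b,E_a)$ and $V=V^\epsilon_{(a,b)}$.
\item $O$ is a component of $B(3\epsilon)$, $H=\Hom(E_{Q'},E_Q)$ with $Q\neq Q'$, and $V=V_{(Q,Q')}$.
\end{itemize}
The phase of $V$ is $\vartheta=\arg\zeta$. The vector fields agree wherever two charts have a summand in common. On $H$ we have
\begin{equation}\label{eq:A}
w\,\DD_{k,V}=w\nabla_{k,V}+tA,\qquad
A=w\bigl(\zeta^{-1}\ad\theta(V)+\zeta\ad\theta(V)^\dagger_k\bigr).
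\end{equation}
Outside $B(4\epsilon)$ we have $A=2$. By Lemma \ref{lem:apriori}, $|A-2|\leq\kappa$ everywhere for large $t$, where $\kappa=\kappa(\epsilon)\to0$ as $\epsilon\to0$. We assume $\kappa\leq1/2$.

\begin{prop}\label{prop:gauge}
For every $N$ there is a gauge such that $\alpha_H(V)\in\cO(N+1)$ on the charts of the second kind, and also on the charts of the first kind outside $B(2\epsilon)$.
\end{prop}
\pf Put $\epsilon_j=(2-2^{-j})\epsilon$. Suppose that $\alpha_H(V)\in\cO(j\delta)$ on all charts, except for inner labels over $B(\epsilon_j)$. This is true for $j=1$. Multiply the inner entries by a cut-off which is $0$ on $B(\epsilon_j)$ and $1$ outside $B(\epsilon_{j+1})$. By a partition of unity independent of $j$, the entries $\alpha_H(V)$ then become a finite sum of sections $f\in\cO(j\delta)$, each supported in a fixed compact subset of a chart. Choose $u_0>0$ so that the flow keeps these compact sets inside their charts up to time $u_0$.

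Let $T_uf$ be the result of transporting $f$ by $\DD_k$ along the flow of $V$ for time $u$. By (\ref{eq:A}), $|T_u|\leq e^{-tu/w}$. Differentiating the transport equation shows that each derivative of $T_uf$ is bounded by
\[
t^C(1+u/w)^Ce^{-tu/w}e^{-2j\delta t}.
\]
Hence $g_f=-w^{-1}\int_0^{u_0}T_uf\,du$ belongs to $\cO(j\delta)$, and
\[
w\,\DD_{k,V}g_f=-f+T_{u_0}f,\qquad T_{u_0}f\in\cO(j\delta+u_0/4).
\]
We may assume $\delta\leq u_0/4$. Put $g=\sum g_f$ and replace $G$ by $G(\id+wg)$. This changes $\alpha$ by $\DD_k(wg)+\cO((j+1)\delta)$, so the hypothesis holds for $j+1$. Finitely many steps suffice.\qed

\subsection{Decay along webs}

\begin{prop}\label{prop:decay}
In the gauge of Proposition {\rm\ref{prop:gauge}}, every label $p$ over $X\setminus B(2\epsilon)$ satisfies
\[
|\alpha_p|\leq C\exp\bigl(-2t\min\{(1-\kappa)\phi_\epsilon(p,\vartheta)\cosh\rho,\ N\}\bigr).
\]
\end{prop}
\pf We have $\DD_k^2+\DD_k\alpha+\alpha\wedge\alpha=0$, and $\DD_k^2$ has no $H$-component. Contract the $H$-component with $wV$. By Cartan's formula, the contraction of $\DD_k\alpha_H$ with $V$ is $\DD_{k,V}\alpha_H-\DD_k(\alpha_H(V))$ plus a term bounded by $|dV||\alpha_H|$. Since $w|dV|$ is bounded,
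\begin{equation}\label{eq:ode}
|w\nabla_{k,V}\alpha_H+tA\alpha_H|\leq C\bigl(|\alpha_H|+|(\alpha\wedge\alpha)_H|+e^{-2Nt}\bigr).
\end{equation}

For $p\in\cR_\epsilon$ put $\nu(p)=|\alpha_p|$ outside $B(2\epsilon)$. Over $B(2\epsilon)$ put $\nu(p)=|\alpha_{QQ'}|$, where $(Q,Q')$ are the blocks of $p$. The terms of $(\alpha\wedge\alpha)_H$ with a diagonal (or block diagonal) factor are $O(|\alpha_H|)$. The others are bounded by products $\nu(a,c)\nu(c,b)$ with both labels in $\cR_\epsilon$.

Fix $\zeta$, and follow $V^\epsilon$ backwards from $p$, writing $(a_u,b_u)$ for the label at time $u$. On leaving $B(2\epsilon)$, jump to the label with the same blocks for which $\nu$ is largest. This costs a factor at most $r$. Stop at the time $\ell$ at which an inner label reaches $\del B(2\epsilon)$, or at $\ell=2N$ if that comes first. The flow is straight in $B(3\epsilon)$, so the number of jumps is bounded. Integrating (\ref{eq:ode}) gives
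\[
\nu(p)\leq C\max\Bigl\{e^{-2(1-\kappa)t\ell/w},\ \ \sup_{u,c}e^{-2(1-\kappa)tu/w}\,\nu(a_u,c)\,\nu(c,b_u),\ \ e^{-2Nt}\Bigr\}.
\]
We also have $\nu\leq Ce^{-2\delta t}$. By the definition of $\epsilon$-webs,
\[
\phi_\epsilon(p)\leq u+\phi_\epsilon(a_u,c)+\phi_\epsilon(c,b_u),
\]
and $\phi_\epsilon(p)\leq\ell$ if $\ell<2N$. Induction on $j$ now gives
\[
\nu(p)\leq C_j\exp\bigl(-2t\min\{(1-\kappa)\phi_\epsilon(p)/w,\ N,\ j\delta\}\bigr).
\]
Take $j\delta\geq N$.\qed

From now on we use the gauge of Proposition \ref{prop:gauge} for the parameters $\epsilon$ and $1/\epsilon$.

\begin{cor}\label{cor:decay}
Let $\mathcal K$ be a compact set of pairs $(p,\vartheta)$, with $p=(a,b)$ over $X\setminus D$, and let $\tau,N>0$. Put $\mathcal E=\exp(-2t\min\{\tau\cosh\rho,N\})$. For all sufficiently small $\epsilon$, the following holds on a neighbourhood of $\mathcal K$.
\begin{itemize}
\item[\rm(a)] If no open web of mass at most $\tau$ has its root and phase in $\mathcal K$, then $|\alpha_{ab}|\leq C\mathcal E$.
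\item[\rm(b)] If no closed web of mass at most $\tau$ has a root and phase in $\mathcal K$, then $|\alpha_{ab}||\alpha_{ba}|\leq C\mathcal E$.
\end{itemize}
\end{cor}
\pf By Proposition \ref{prop:cpt}, on $\mathcal K$ we have $\phi(a,b)>\tau$ in case (a), and $\phi(a,b)+\phi(b,a)>\tau$ in case (b). By compactness and the definition of $\phi$, the same inequalities hold near $\mathcal K$ for $(1-\kappa)\phi_\epsilon$ when $\epsilon$ is small. Apply Proposition \ref{prop:decay}.\qed

Any finite number of such estimates can thus be imposed at the same time.

\section{Order of convergence}\label{s:rate}

\subsection{Proof of Theorem \ref{thm:A}}

If $F$ is bounded on $\CC^*$ and $\dxi F=O(w)$, Cauchy's formula reads
\begin{equation}\label{eq:cauchy}
F(\zeta)=F(0)+\frac1\pi\int\frac{\zeta}{\zeta-\zeta'}\,\dxi F(\zeta')\,d\rho'\,d\vartheta',\qquad
F(\infty)-F(0)=\frac1\pi\int\dxi F\,d\rho\,d\vartheta .
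\end{equation}
In particular $\sup|F-F(0)|\leq C\sup|\dxi F|/w$.

We work over a compact subset of $X\setminus D$ chosen before $\epsilon$. Use the first integral to define a diagonal endomorphism $v$ with $\dxi v=\alpha_\xi^{\rm diag}$ and $v(0)=0$. It is $O(e^{-\delta t})$, together with its derivatives along $X$. Put
\[
\Ghat=Ge^{-v},\qquad \ahat=e^v\alpha^{\rm off}e^{-v},
\]
where $\alpha^{\rm off}$ is the off-diagonal part. Corollary \ref{cor:decay} applies to $\ahat$ as well. Since $\dxi G=G\alpha_\xi$, we have
\begin{equation}\label{eq:Ghat}
\dxi\Ghat=\Ghat\ahat_\xi,\qquad \Ghat(0)=\id,\qquad \sigma=e^{-v(\infty)}\Ghat(\infty)^{-1}.
\end{equation}
For $\tau<\inf_Km$, Corollary \ref{cor:decay}(a) and (\ref{eq:cauchy}) give, near $K$,
\begin{equation}\label{eq:off}
\Ghat=\id+O(e^{-2\tau t}).
\end{equation}
Hence the off-diagonal entries of $\sigma$ are $O(e^{-2\tau t})$, which is Theorem \ref{thm:A}.\qed

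\subsection{A holomorphic form on the spectral curve}

Now assume Condition \ref{cond}. We identify diagonal endomorphisms of $E_{|X\setminus D}$ with functions on $\Sigma^\circ$. Let $\eta$ be the diagonal part of $\nabla_h-\nabla_\infty$. It is a $(1,0)$-form on $\Sigma^\circ$.

\begin{lem}\label{lem:eta}
The form $\eta$ extends to a holomorphic form on $\widetilde\Sigma$.
\end{lem}
\pf The projection $\Pi_a$ is holomorphic and commutes with $\theta$. Therefore
\[
\delbar\eta_a=\tr(\Pi_aR(h))=-t^2\tr(\Pi_a[\theta,\theta^\dagger_h])=0 .
\]
It remains to show that $\eta$ is bounded near a point of $\widetilde\Sigma$ over $D$. Write the projection there as $z=y^n$, and let $e$ be a frame of $L$. This point contributes a direct summand of $E$ with frame $e_j=y^je$, $0\leq j<n$. The eigenvector corresponding to $e$ at the point $y$ is $e(y)=\frac1n\sum_jy^{-j}e_j$. The dual eigencovector $e^*(y)$ sends $e_j$ to $y^j$, and vanishes on the other summands.

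In the frame of $E$ made from all the summands, write $\nabla_h=d+\Gamma\,dz$ with $\Gamma$ smooth. Then
\[
e^*(y)\bigl(\nabla_he(y)\bigr)=-\frac{n-1}2\,\frac{dy}y+O(|y|^{1-n})\,dz .
\]
The last term is bounded, because $dz=ny^{n-1}dy$. By the definition of $h_\infty$, the connection form of $\nabla_\infty$ in the frame $e$ is also $-\frac{n-1}2\frac{dy}y$ up to a bounded form.\qed

\subsection{Proof of Theorem \ref{thm:B}}

Let $K'\supset K$ be the complement of small open discs around the points of $D$. Then $\pi^{-1}(K')$ is connected, and it carries $H_1(\widetilde\Sigma)$. Over $K'$ write $k=h_\infty e^u$ with $u$ real and diagonal, and put $f=u-v(\infty)$. By (\ref{eq:Ghat}),
\begin{equation}\label{eq:s}
s_t=e^f\,\Ghat(\infty)^{-1}.
\end{equation}
Since $\tr\ahat_\xi=0$, the bounded function $\det\Ghat$ is holomorphic in $\zeta$, and so it equals $1$. Also $\det s_t=1$, and $\mathrm{Im}f$ is small. Hence
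\begin{equation}\label{eq:trace}
\sum_{a\in\Sigma_x}f(a)=0 .
\end{equation}

Put $\beta=\del u+\alpha_X^{\rm diag}-d_Xv$. Then
\begin{equation}\label{eq:ab}
\Ghat^{-1}\DD_h\Ghat=\nab+d\bar\xi\,\dxi+\ahat,\qquad
\nab=\nabla_\infty+t\zeta^{-1}\lambda+t\zeta\bar\lambda+\beta .
\end{equation}
We have $\eta=\del u+(\sigma^{-1}\del_k\sigma)^{\rm diag}$, so (\ref{eq:ends}) gives
\begin{equation}\label{eq:beta}
\beta(0)=\eta,\qquad\beta(\infty)=df-\bar\eta .
\end{equation}
The diagonal part of the flatness of (\ref{eq:ab}) gives
\begin{equation}\label{eq:dbeta}
|d_X\beta_a|+|\dxi\beta_a|/w\leq C\sum_{b\neq a}|\alpha_{ab}||\alpha_{ba}| .
\end{equation}

Let $\tau<M$. By Corollary \ref{cor:decay}(b), the right side of (\ref{eq:dbeta}) is $O(e^{-2\tau t})$. Hence $df=\eta+\bar\eta+O(e^{-2\tau t})$. So the harmonic form $\eta+\bar\eta$ has periods $O(e^{-2\tau t})$ on $\widetilde\Sigma$, and it is therefore $O(e^{-2\tau t})$ itself. The same then holds for $df$. Using (\ref{eq:trace}) and (\ref{eq:cauchy}), we obtain
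\begin{equation}\label{eq:diag}
\eta,\ f,\ \beta=O(e^{-2\tau t})\qquad(\tau<M).
\end{equation}
Now (\ref{eq:off}), (\ref{eq:s}) and (\ref{eq:diag}) prove the theorem for $\ell=0$, on a neighbourhood of $K$. Moreover $du$ is tempered, by the above formula for $\eta$. Hence $s_t=e^u\sigma$ is tempered with respect to $\nabla_\infty$. Interpolation, starting from a slightly larger $\tau$, gives the estimate for every $\ell$.\qed

\section{The leading term in the smooth case}\label{s:smooth}

In this section $\Sigma$ is smooth and connected. Then $X$ has genus at least $2$, because otherwise $\Sigma$ would be a union of sections of the form $c\,dz$.

\subsection{Spectral networks}

An \emph{open charge} with label $(a,b)$ is a homology class of paths from $b$ to $a$. It continues to nearby labels, and $Z_\gamma$ is then a holomorphic function with $dZ_\gamma=\lambda_{(a,b)}$. A \emph{closed charge} is an element of $H_1(\Sigma,\mathbb Z)$. We call $|Z_\gamma|$ the mass of $\gamma$.

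The monodromy of $\nabla_\infty$ around a point of ramification index $n$ is $(-1)^{n-1}$. So the transports along two paths in $\Sigma^\circ$ which are homologous in $\Sigma$ agree up to a sign independent of $L$. We attach formal symbols to paths, subject to these sign relations. They are multiplied by concatenation, like matrix entries. Choosing a path for each charge, we obtain a symbol $Y_\gamma$ and a transport $\Hol_\gamma$.

\begin{lem}\label{lem:prop}
If $\gamma,\gamma'$ are open charges and $Z_\gamma/Z_{\gamma'}$ is a positive constant, then their labels are equal or disjoint.
\end{lem}
\pf The labels cannot be opposite. If they share exactly one sheet, then $\lambda_{(a,b)}/\lambda_{(b,c)}$ is a non-zero real constant for three distinct sheets $a,b,c$. On the Galois closure of $\pi$, $\lambda_{(a,b)}$ is a section of the pull-back of $K_X$, so it has a zero. The three sheets meet there at one ramification point, where the fibre coordinate of $T^*X$ is a coordinate on $\Sigma$. Hence the ratio tends to $(\omega_1-\omega_2)/(\omega_2-\omega_3)$ for three distinct roots of unity. This number is not real.\qed

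A phase $\vartheta$ is \emph{generic} if the following hold.
\begin{description}
\item[(G1)] If a path in $\Sigma$ is closed, or joins two points of one fibre over $D$, then the integral of $\lambda$ along it is not in $e^{i\vartheta}(\RR\setminus\{0\})$.
\item[(G2)] Two curves $\arg Z_\gamma=\vartheta$ and $\arg Z_{\gamma'}=\vartheta$ share an arc only if $Z_\gamma/Z_{\gamma'}$ is constant.
\end{description}
Only countably many phases are excluded. For (G2), note that a non-constant ratio is positive on countably many analytic arcs, and each arc excludes at most one phase.

A point $x\notin D$ is \emph{generic} if it satisfies two conditions. First, for each open charge at $x$, the number $Z_\gamma(x)$ is non-zero and has generic argument. Second, two of these arguments coincide only if $Z_\gamma/Z_{\gamma'}$ is constant. The other points lie in a countable union of real analytic arcs.

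Let $\vartheta$ be generic, and let $\cW_\vartheta(N)\subset X$ be the union of the open webs of phase $\vartheta$ and mass at most $N$. By (G1) and (\ref{eq:Z}), there is no closed web and no periodic trajectory of this phase, and webs meet $D$ only where their leaves begin. By Lemma \ref{lem:finite}, the webs lie on finitely many local analytic curves $\arg Z_\gamma=\vartheta$ on the Galois closure. By (G2) and Lemma \ref{lem:prop}, their junctions lie in a finite set. So the masses of leaves ending at junctions are bounded below. It follows that there are finitely many such webs, up to prolonging the root edge.

Thus $\cW_\vartheta(N)$ is a finite graph, and we include $D$ among its vertices. Each edge is oriented and carries one label, or several disjoint labels. A \emph{wall} is an edge together with one of its labels. Near $D$ the only walls are the primary ones.

\begin{lem}\label{lem:airy}
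Let $Q\in\Sigma_P$ have ramification index $n$. Let $\nabla$ be a connection on $L$ over a small circle around $P$. For each primary wall $e$ in the block $Q$, with label $(a,b)$, take an unknown $\Phi_e\in\Hom(L_b,L_a)$. Consider the following equation: the counterclockwise transport around the circle, with the factor $\id+\Phi_e$ inserted at each wall, is the identity of $E_Q$.

It has a solution if and only if $\nabla$ has monodromy $(-1)^{n-1}$ around $Q$, and the solution is then unique. Each $\Phi_e$ is a constant, independent of $\nabla$, times the transport along a path over the circle. For $n=2$, $\Phi_e$ is the transport from $b$ to $a$ along the lift of the clockwise circle.
\end{lem}
\pf The transport $T$ of $\nabla$ on $E_Q$ is a weighted $n$-cycle. The equation forces $\det T=1$, which is the condition on the monodromy. All such $T$ are conjugate by diagonal matrices, so it remains to prove existence and uniqueness for one of them. The case $n=1$ is trivial.

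With $z=y^n$, we have $W_{(a,b)}\sim c\,(y_a^{n+1}-y_b^{n+1})$ for some $c\neq0$. So the tangent directions and labels of the primary walls are the singular directions and labels of the exponential factors $e^{-i\vartheta}c\,y^{n+1}$ at $z=\infty$. Walls with a common tangent have disjoint labels, and their factors commute. By the irregular Riemann--Hilbert correspondence \cite[Chapter IV]{Ma}, a solution is the same as an algebraic connection on $\CC$ together with an isomorphism of its completion at $\infty$ with a fixed irreducible formal connection. The Airy equation $\psi^{(n)}=c'z\psi$, for suitable $c'$, gives one solution.

Let $\mathcal M$ and $\mathcal M'$ be two solutions. Deligne's index formula \cite[Chapter IV]{Ma} says that $\dim H^0-\dim H^1$ of a connection on $\CC$ is its rank minus its irregularity at $\infty$. For $\Hom(\mathcal M,\mathcal M')$ this is
\[
n^2-n(n-1)\frac{n+1}n=1 .
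\]
So there is a non-zero morphism. It induces a scalar on the irreducible formal connection, and hence the Stokes factors agree. For $n=2$ the solution is found by multiplying three triangular matrices.\qed

We attach to each wall $e$ a sum $\sS_e=\sum\mu(\gamma)Y_\gamma$ over the charges of the webs with root on $e$. It is determined by the following rules.
\begin{description}
\item[(R1)] Near $D$, $\sS_e$ is given by Lemma \ref{lem:airy}.
\item[(R2)] Along a wall, the charges are continued and the coefficients are constant.
\item[(R3)] Go counterclockwise around a vertex outside $D$, with the factor $1+\sS_e$ at each outgoing wall and $1-\sS_e$ at each incoming wall. The ordered product is $1$ modulo symbols of mass at least $N$.
\end{description}
Indeed, consider a non-zero product of symbols of webs at a vertex. No sheet is repeated in it, since there are no closed webs. So it is, up to sign, the symbol of an open web. The coefficient of $Y_\gamma$ in (R3) therefore expresses $\mu(\gamma)$ on the outgoing wall in terms of its value on the incoming wall and of lighter charges. Induction on the mass gives existence and uniqueness. The result does not depend on $N$.

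For an open charge $\gamma$ at a generic point $x$, take $\mu(\gamma)$ from the network of phase $\arg Z_\gamma(x)$, with $\mu(\gamma)=0$ if $\gamma$ does not occur. We define
\[
A_\gamma(x)=\mu(\gamma)\Hol_\gamma .
\]

\subsection{Stokes factors}

Fix a generic point $x$, and a number $N$ such that $N+1$ is not the mass of a charge at $x$. We call a quantity \emph{negligible} if it is $O(e^{-2Nt})$, and we write $\approx$ for equality up to negligible terms. Charges of webs of mass at most $N+1$, of any phase, and their local continuations are called \emph{light}. By Lemma \ref{lem:finite} there are locally finitely many.

We shall work near $x$ and near finitely many fixed paths. By Corollary \ref{cor:decay}(a), there is $\rho_0$ such that $\ahat=O(e^{-2(N+1)t})$ there for $|\rho|\geq\rho_0-1$. For $|\rho|\leq\rho_0$ we apply Corollary \ref{cor:decay} with exponent $N+1$, finitely many times, on compact sets chosen before $\epsilon$.

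Along a short arc we trivialize $E$ by $\nab$. If the arc has length $\ell_0$ and $|\rho|\leq\rho_0$, this distorts norms by at most $Ce^{C\ell_0t}$. All arcs are taken so short that these losses are absorbed by the gap between $N+1$ and $N$, and that $\ahat$ remains exponentially small near $x$ and the fixed paths.

Let $\cY_\gamma$ be the transport of $\nab$ along the path chosen for $\gamma$. By (\ref{eq:diag}),
\begin{equation}\label{eq:Y}
\cY_\gamma=\exp\bigl(-t\zeta^{-1}Z_\gamma-t\zeta\overline{Z_\gamma}\bigr)\Hol_\gamma\,\bigl(1+O(e^{-2\tau t})\bigr)\qquad(\tau<M).
\end{equation}
We write $\sS_e(\cY)$ for the result of substituting $\cY_\gamma$ for $Y_\gamma$.

\begin{prop}\label{prop:stokes}
Let $\vartheta$ be generic, $\arg\zeta=\vartheta$ and $|\rho|\leq\rho_0$. For small $\epsilon$, the transports of $\nab$ satisfy the sign relations up to negligible relative errors, for any finitely many given paths. Let a short arc have its ends off $\cW_\vartheta(N+1)$ and cross this graph transversally, away from the vertices. Then the transport of $\nab+\ahat$ along the arc is, up to negligible terms, the ordered product of the factors $\id\pm\sS_e(\cY)$. The sign is $+$ for a crossing from right to left.
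\end{prop}
\pf Surround the vertices by circles of small radius $\ell_0$. Surround the remaining parts of the edges by thin disjoint strips. In this proof, errors are $O(e^{-2(N+1)t+C\ell_0t})$, with $C$ independent of $\ell_0$.

Outside the circles, $\ahat_p\approx0$ except in the interior of a strip whose edge carries the label $p$. Also $d_X\beta\approx0$, by (\ref{eq:dbeta}) and the absence of closed webs. For a wall $e$ with label $p$, put $\Phi_e=-\int\ahat_p$, where the integral is taken across the strip from right to left. The labels on one edge are disjoint, so the transport across the strip is $\approx\id+\sum\Phi_e$.

For the same reason, flatness gives $\nab\ahat_p\approx0$ in the strip. The transport of $\nab$ on $\Hom(L_b,L_a)$ along the edge is bounded in the forward direction, by (\ref{eq:Y}). By Stokes' theorem, the value of $\Phi_e$ at a later cross-section is approximately the transport of its value at an earlier one. This is (R2).

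The connection $\DD_h$ has trivial monodromy around every circle. Consider first the circle around $P\in D$. For any given $N'$, a small enough circle meets only the primary walls of $\cW_\vartheta(N')$. So the equations of Lemma \ref{lem:airy} hold for the $\Phi_e$ up to $O(e^{-2N't+C\ell_0t})$, and all their terms are $O(e^{C\ell_0t})$. Taking determinants, we see that $\nab$ has the right monodromy up to such an error. Together with $d_X\beta\approx0$, this gives the sign relations.

Normalize $T$ by a diagonal conjugation. The polynomial system of Lemma \ref{lem:airy} has a single solution. By the Nullstellensatz, a fixed power of the difference between each unknown and its value lies in the ideal of the equations. Taking $N'$ large, we obtain $\Phi_e\approx\sS_e(\cY)$ on this circle.

At any other vertex, both $(\Phi_e)$ and $(\sS_e(\cY))$ satisfy (R3) approximately. Their entries are $O(e^{-\delta't})$, with $\delta'>0$ independent of $\ell_0$. Let $\mathcal E$ be the largest value of $|\Phi_e-\sS_e(\cY)|$ at an end of a strip. Subtract the two relations. Up to a factor $Ce^{C\ell_0t}$ and a negligible term, the error on an outgoing wall is at most the error on the incoming wall with the same label, if there is one, plus $e^{-\delta't}\mathcal E$.

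There are no periodic trajectories, so following a label backwards through the graph terminates. Hence $\mathcal E\leq Ce^{(C\ell_0-\delta')t}\mathcal E$ up to a negligible term. For small $\ell_0$ this gives $\mathcal E\approx0$, and the proposition follows.\qed

\subsection{Open charges}

\begin{prop}\label{prop:open}
For some $\delta>0$ we have, at $x$,
\[
\Ghat(\infty)\approx\id-\frac1{\pi i}\sum_{\gamma\ \mathrm{open},\ |Z_\gamma|<N}\mu(\gamma)K_0(2t|Z_\gamma|)\bigl(\Hol_\gamma+O(e^{-\delta t})\bigr).
\]
\end{prop}
\pf Let $\vartheta_j$ run over the arguments of $Z_\gamma(x)$ for the light charges $\gamma$. They are generic. For fixed $j$, the corresponding functions $\arg Z_\gamma$ coincide near $x$, and their labels are equal or disjoint. Choose a short arc from $x^-$ through $x$ to $x^+$ along which this function increases strictly. It crosses the walls from right to left.

Take $\psi>0$ small. Over the sector $|\vartheta-\vartheta_j|\leq\psi$, only these labels can be non-negligible on the arc, and $\ahat\approx0$ at $x^\pm$. In particular $\ahat\wedge\ahat\approx0$ and $\dxi\beta\approx0$ there. Outside all these sectors, $\ahat_\xi(x)\approx0$.

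Put $g^\pm=\int_{x^\pm}^x\ahat$. Flatness of (\ref{eq:ab}) gives $\dxi g^\pm\approx\ahat_\xi(x)$. For $\vartheta\geq\vartheta_j+\psi/2$ no root of a light web lies between $x^-$ and $x$, so $g^-\approx0$. Similarly $g^+\approx0$ for $\vartheta\leq\vartheta_j-\psi/2$.

Let $g=g^-$ for $\vartheta>\vartheta_j$, and $g=g^+$ for $\vartheta<\vartheta_j$. Cut $g$ off near the edges of the sectors and near $|\rho|=\rho_0$, where it is negligible. By (\ref{eq:Ghat}), $\Psi=\Ghat(\id-g)$ satisfies $\dxi\Psi/w\approx0$ off the rays $\vartheta=\vartheta_j$. By Proposition \ref{prop:stokes}, its jump across such a ray is
\[
\Ghat(g^+-g^-)\approx\Ghat\sum_{\arg Z_\gamma=\vartheta_j}\mu(\gamma)\cY_\gamma ,
\]
where the sum is over light charges. Cauchy's formula (\ref{eq:cauchy}), applied in the sense of distributions, gives
\[
\Ghat(\infty)-\id\approx\frac i{2\pi}\sum_\gamma\mu(\gamma)\int_{-\rho_0}^{\rho_0}\Ghat\,\cY_\gamma\,d\rho ,
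\]
each integral being taken on the ray $\arg\zeta=\arg Z_\gamma$. Now use (\ref{eq:off}), (\ref{eq:Y}) and $\int_{\RR}e^{-y\cosh\rho}d\rho=2K_0(y)$.\qed

\subsection{Closed charges}

Let $\wp$ be a path in $\Sigma^\circ$ which is closed or has both ends over $x$. We shall define numbers $\omega(\gamma,\wp)$ for the closed charges of mass less than $N$.

Call $\vartheta_0$ \emph{critical} if it is the phase of a closed web of mass at most $N+1$. There are finitely many critical phases, and none is generic. Put $\wp$ in general position. Then the $Z_\gamma$ of light charges do not vanish on $\pi(\wp)$, and $\pi(\wp)$ meets their curves $\arg Z_\gamma=\vartheta_0$ transversally, at finitely many interior points $y$.

Let $\wp_y$ be a short arc of $\pi(\wp)$ around $y$, with tangent vector $\dot\wp$ at $y$. Order the sheets $a$ by the value of $\mathrm{Im}(e^{-i\vartheta_0}a(\dot\wp))$, breaking ties arbitrarily. For a light charge with label $(a,b)$ and $\arg Z_\gamma(y)=\vartheta_0$, the function $\arg Z_\gamma$ increases along $\wp_y$ if $a>b$, and decreases if $a<b$.

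A matrix $S$ near the identity factors uniquely as $S=S_-\sD(S)S_+$. Here $\sD(S)$ is diagonal, $S_+$ is unipotent with off-diagonal entries only for $a>b$, and $S_-$ is unipotent with off-diagonal entries only for $a<b$.

Choose $\psi>0$ small compared with the arcs, with $\vartheta_0+\psi$ generic. After moving $\wp$ slightly, $\wp_y$ avoids the vertices of $\cW_{\vartheta_0+\psi}(N+1)$. Let $\sS_y$ be the ordered product of the factors $1\pm\sS_e$ along $\wp_y$, with all symbols continued to $y$. Let $a(y)$ be the sheet of $\wp$ over $y$. Define $\omega$ by the formal identity
\begin{equation}\label{eq:omega}
\sum_{\vartheta_0}\sum_y\log\sD(\sS_y)_{a(y)a(y)}=-\sum_\gamma\omega(\gamma,\wp)Y_\gamma .
\end{equation}
The charges contributed by $\vartheta_0$ are closed and satisfy $\arg Z_\gamma=\vartheta_0$. For such a charge put
\[
I_\gamma=\frac1{2\pi i}\int_{-\rho_0}^{\rho_0}\cY_\gamma\bigl(e^{\rho+i(\vartheta_0+\psi)}\bigr)\,d\rho .
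\]
We use (\ref{eq:Y}), and rotate the contour in the main term. For small $\psi$ and $|Z_\gamma|\leq N+1$ we get
\begin{equation}\label{eq:I}
I_\gamma=\frac1{\pi i}K_0(2t|Z_\gamma|)\bigl(\Hol_\gamma+O(e^{-\delta t})\bigr).
\end{equation}

\begin{prop}\label{prop:closed}
We have
\[
\int_\wp(df-\eta-\bar\eta)\approx\sum_{|Z_\gamma|<N}\omega(\gamma,\wp)I_\gamma .
\]
The numbers $\omega(\gamma,\wp)$ do not depend on the choices made. They are additive in $\wp$ and depend only on its class in $H_1(\Sigma,\Sigma_x)$.
\end{prop}
\pf By (\ref{eq:beta}) and (\ref{eq:cauchy}), the left side is
\[
\frac1\pi\int\Bigl(\int_\wp\dxi\beta\Bigr)d\rho\,d\vartheta .
\]
By (\ref{eq:dbeta}) and Corollary \ref{cor:decay}, the only non-negligible contributions come from the products of the arcs $\wp_y$ with the rectangles $|\rho|\leq\rho_0$, $|\vartheta-\vartheta_0|\leq\psi$.

Fix one of them. Let $S(\zeta)$ be the transport of $\nab+\ahat$ along $\wp_y$ in our trivialization, which is close to the identity. Put $F=\log\sD(S)_{a(y)a(y)}$. Let $S'$ be the same transport written in fixed bases of the eigenlines at the two ends. It is obtained from the transport of $\DD_h$, which is holomorphic in $\zeta$, by composing with $\Ghat^{\pm1}$ at the ends. Since $\ahat\approx0$ at the ends, $S'$ is holomorphic up to negligible terms.

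The matrices $S$ and $S'$ differ by the diagonal transports of $\nab$ on the left and on the right. The map $\sD$ commutes with such multiplications. The logarithm of the transport of $\nab$ along $\wp_y$ is a holomorphic function minus $\int_{\wp_y}\beta$. Therefore
\[
\dxi F\approx\int_{\wp_y}\dxi\beta ,
\]
where $\beta$ is taken on the sheet $a(y)$.

We now find the boundary values of $F$. On $|\rho|=\rho_0$ we have $F\approx0$. On $\vartheta=\vartheta_0-\psi$, only labels with $a>b$ are non-negligible before $y$, and only labels with $a<b$ after $y$. So $S\approx S_-S_+$, and again $F\approx0$. On $\vartheta=\vartheta_0+\psi$, Proposition \ref{prop:stokes} gives $S\approx\sS_y(\cY)$. Green's formula yields
\[
\frac1\pi\int\dxi F\,d\rho\,d\vartheta\approx\frac i{2\pi}\int_{-\rho_0}^{\rho_0}\log\sD(\sS_y(\cY))_{a(y)a(y)}\,d\rho .
\]
The series (\ref{eq:omega}) converges after this substitution, because its variables are exponentially small. For small $\psi$, its terms of mass greater than $N+1$ have negligible sum. Those of mass between $N$ and $N+1$ are negligible by (\ref{eq:I}). This proves the formula.

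Suppose that $\sum_{|Z_\gamma|<N}n_\gamma I_\gamma\approx0$ for every $L$, where the $n_\gamma$ are independent of $L$ and almost all zero. We claim that every $n_\gamma$ is zero. Otherwise (\ref{eq:I}) gives $\sum n_\gamma\Hol_\gamma=0$ for every $L$, where the sum is over the lightest charges with $n_\gamma\neq0$. But twisting $L$ by a flat unitary line bundle multiplies $\Hol_\gamma$ by the holonomy of that bundle along $\gamma$. Distinct charges give distinct characters of the Picard torus, and these are linearly independent.

A change of $\rho_0$ or $\psi$ changes $I_\gamma$ negligibly, because $\dxi\beta\approx0$ between the two rays. For small $\epsilon$, one gauge serves any finite number of choices. Finally, the left side of the formula is additive and depends only on the homology class of $\wp$. The claim therefore gives the remaining assertions.\qed

Let $\cH_\gamma$ be the harmonic $1$-form on $\Sigma$ whose periods are $\omega(\gamma,\cdot)$. Let $F_\gamma(x)$ be the trace-free diagonal endomorphism of $E_x$ whose entries satisfy
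\[
F_\gamma(a)-F_\gamma(b)=\omega(\gamma,\wp)-\int_\wp\cH_\gamma
\]
for every path $\wp$ from $b$ to $a$. For a closed charge $\gamma$ we define
\[
A_\gamma(x)=\Hol_\gamma\,F_\gamma(x).
\]
Only finitely many charges of bounded mass have $A_\gamma(x)\neq0$.

\subsection{Proof of Theorem \ref{thm:C}}

Apply Proposition \ref{prop:closed} to a basis of $H_1(\Sigma,\Sigma_x)$. On closed paths it says that the harmonic form $\eta+\bar\eta+\sum I_\gamma\cH_\gamma$ has negligible periods, so this form is negligible. On the other paths it then gives, with (\ref{eq:trace}),
\[
f(x)\approx\sum_{\gamma\ \mathrm{closed},\ |Z_\gamma|<N}I_\gamma F_\gamma(x).
\]
Insert this, (\ref{eq:I}) and Proposition \ref{prop:open} into (\ref{eq:s}). If $m_*(x)<\infty$, take $N>m_*(x)$. The charges of mass $m_*(x)$ give the stated leading term. The heavier charges and the quadratic terms are exponentially smaller. If $m_*(x)=\infty$, we get $s_t(x)\approx\id$ for arbitrarily large $N$.

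When $L$ is twisted by a flat unitary line bundle, each entry of $A(x)$ becomes a linear combination of distinct characters of the Picard torus, up to a common factor of modulus one. By the definition of $m_*(x)$, at least one of these combinations is non-trivial. Its zero set is a proper real analytic subset. This completes the proof. Comparison with Theorem \ref{thm:B} also gives $m_*(x)\geq\min\{m(x),M\}$.\qed

\subsection{Examples}\label{ss:ex}

\begin{example}\rm
Let $r$ be arbitrary, and let $P\in D$ be a point with $|\Sigma_P|=r-1$. Let $x$ be a generic point near $P$, and let $p$ be an inner label over $x$. The lightest open webs at $x$ are the two primary leaves, so $m(x)=|W_p|<M$. By Lemma \ref{lem:airy}, their coefficients are $\pm1$. By (\ref{eq:s}), (\ref{eq:diag}) and Proposition \ref{prop:open}, for \emph{every} $L$ the operator norm satisfies
\[
|s_t(x)-\id|\sim\frac1\pi K_0\bigl(2t\,m(x)\bigr).
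\]
So the exponents in Theorems \ref{thm:A} and \ref{thm:B} are attained. In rank two this agrees with the decay of the fiducial solution of \cite{MSWW}.
\end{example}

\begin{example}\rm
Let $r=2$. There are no junctions, so every open web at a generic point has $\mu=\pm1$. Suppose that the shortest saddle connection is unique and joins two distinct points of $D$. Let $\gamma$ be its lift to $\Sigma$, which is a loop with $|Z_\gamma|=M$.

A limit of walls of mass less than $M$ cannot contain a saddle connection. Hence the only terms of mass at most $M$ in (\ref{eq:omega}) are products of the two walls issuing from the ends of the shortest one. Each crossing of $\wp$ with $\gamma$ contributes $\pm Y_\gamma$. As $\omega(\gamma,\cdot)$ is homological, it is the intersection number with $\gamma$, up to sign. Since $Z_\gamma\neq0$, the form $\cH_\gamma$ is non-zero. It is also odd under the involution of $\Sigma$, so $F_\gamma(x)\neq0$ for almost all $x$. Consequently
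\[
m_*(x)=\min\{m(x),M\}\qquad\text{for almost all }x .
\]
In particular, $M$ cannot be omitted from Theorem \ref{thm:B}.
\end{example}

\end{document}
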